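# The critical window of topological trivialization for spherical spin glasses and spiked tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limiting law of the landscape of a spherical spin glass at the topological trivialization transition. When the signal is within $O(N^{-1/3})$ of its critical value, the numbers of critical points of each fixed index, their energy differences and their rescaled distances converge jointly in distribution. The limits form one family with a single parameter. This family is the same for every finite mixture with a term of degree at least three, for Gaussian and deterministic external fields, and for the $(p,k)$ spiked tensor model with $k<p$. It is built from the Airy$_1$ point process, a Gaussian 3-tensor and a Gaussian vector.

## 1. Introduction

A random function of many variables often has exponentially many critical points, and a strong signal can remove almost all of them. This is topological trivialization. The Kac–Rice formula locates the transition and gives the mean number of critical points on both sides. It does not tell us what a sample looks like at the transition: how many local minima it has, how deep they are, or where they lie. We answer these questions for spherical spin glasses and spiked tensors.

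Let $\xi$ be a polynomial of degree at least three with nonnegative coefficients and $\xi(0)=\xi'(0)=0$. Let $H_N^0$ be the centered Gaussian field on $S^{N-1}(\sqrt N)$ with covariance $N\xi(\sigma\cdot\sigma'/N)$. Put

$$\alpha_0=\frac{\xi'(1)}{\xi''(1)}\in(0,1),\qquad \theta=\frac{\xi'''(1)}{\xi''(1)}>0,\qquad m_c=\sqrt{1-\alpha_0}.\tag{1.1}$$

Fix $\kappa\in\mathbb R$ and a sequence $\delta_N$ with $N^{1/3}\delta_N\to\kappa$. The *field model* is

$$H_N(\sigma)=H^0_N(\sigma)-h_N\,\mathbf g\cdot\sigma,\qquad h_N^2=\xi''(1)(m_c^2+\delta_N),\tag{1.2}$$

where $\mathbf g$ is an independent standard Gaussian vector. Its trivialization threshold is $\delta_N=0$ [5, 9].

Next fix $\mathbf v_0\in S^{N-1}(\sqrt N)$, write $m(\sigma)=\sigma\cdot\mathbf v_0/N$, and let $k\ge1$ be an integer with $(k-1)\alpha_0<1$. The *spiked model* is

$$H_N(\sigma)=H_N^0(\sigma)-\frac{\lambda_NN}{k}m(\sigma)^k,\qquad \lambda_N=\lambda_c\Big(1+\frac{1-(k-1)\alpha_0}{2m_c^2}\delta_N\Big),\tag{1.3}$$

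with $\lambda_c=\sqrt{\xi''(1)}\,m_c^{2-k}$. For $\xi(t)=t^p$ this is the $(p,k)$ spiked tensor model, and the condition on $k$ reads $k<p$. The value $\lambda_c$ is then the threshold $\lambda^{(2)}(p,k)$ of Auffinger, Ben Arous and Li [3], at which the informative minimum reaches the boundary of the high-latitude region. When $k\geq2$ we count only critical points with $|m(\sigma)-m_c|\le\varepsilon_0$, for a small fixed $\varepsilon_0=\varepsilon_0(\xi,k)>0$. In all other cases we count on the whole sphere.

Let $\mathrm{Crt}_{N,\ell}$ be the number of critical points of index $\ell$, and let $H_*$ be the lowest value among the local minima counted. We rescale energies and distances to

$$\frac{\theta}{\sqrt{\xi''(1)}}\big(H_N(\sigma)-H_*\big)\qquad\text{and}\qquad\sqrt\theta\,N^{-1/3}|\sigma-\sigma'|.$$

Let $\mathcal C_{N,\ell}$ be the list of critical points of index at most $\ell$, ordered by energy, in which we record only the indices, rescaled energies and rescaled pairwise distances. Finally, let $x_0<x_1<\cdots$ be the reflected Airy$_1$ point process, so that $-x_0$ has the GOE Tracy–Widom law. Our main result is the following.

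**Theorem 1.1.** *There are random finite lists $\mathcal C_\ell(\kappa)$, whose laws do not depend on $\xi$, such that in the field model*

$$\mathcal C_{N,\ell}\Rightarrow\mathcal C_\ell(\kappa)\qquad\text{for every }\ell\ge0 .$$

*The limiting energies are almost surely distinct and the limiting distances are positive. In particular $(\mathrm{Crt}_{N,\ell})_{\ell\geq0}$ converges in law to a sequence $(\mathcal N_\ell(\kappa))_{\ell\ge0}$, and*

$$\lim_{N\to\infty}\mathbb E\,\mathrm{Crt}_{N,\ell}=\mathbb E\,\mathcal N_\ell(\kappa)=2e^{-\kappa^3/24}\,\mathbb E\,e^{-\kappa x_\ell/2}.\tag{1.4}$$

*For each $t>0$, the list of all critical points of rescaled energy at most $t$, of any index, also converges to a finite list whose law depends only on $\kappa$ and $t$.*

**Theorem 1.2.** *In the spiked model, $\mathcal C_{N,\ell}\Rightarrow\mathcal C_\ell(\kappa)$ for every $\ell$, with the same limits, and (1.4) holds.*

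Thus the competing minima differ in energy by order one and have mutual overlaps $1-O(N^{-1/3})$.

**Corollary 1.3.** *In both models $\mathbb P(\mathrm{Crt}_{N,0}=1)$ converges to a universal function $\pi(\kappa)$. We have $\pi(\kappa)<1$ for every $\kappa$, and $\pi(\kappa)\to1$ as $\kappa\to+\infty$.*

**Remark 1.4** (The limit). Seen from a critical point, the rescaled Hamiltonian is formally

$$\tfrac12\,y\cdot Ay-\tfrac16T[y,y,y]+\tfrac12|y|^2\,g\cdot y,\qquad y\in\ell^2,$$

plus a polynomial in $|y|^2$ whose quartic term has an infinite coefficient. Here $A$ is diagonal with entries $x_j-x_\ell$, and $T,g$ are standard Gaussian tensors. The first two terms also diverge at the other critical points. We show that these points still converge to a measurable function of $(x,T,g)$, specified by (2.3), (2.4) and (3.3).

**Remark 1.5.** We do not obtain a closed formula for $\pi(\kappa)$. We do not prove that $\pi(\kappa)\to0$ as $\kappa\to-\infty$, or decide whether $\sum_\ell\mathcal N_\ell(\kappa)$ is finite when $\kappa\le0$. The case $k\ge p$ is not covered.

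We close with earlier work and an outline. The window $N^{-1/3}$ and the Tracy–Widom form of the mean (1.4) were found by Fyodorov and Nadal [11] for a confined Gaussian potential, by Fyodorov and Le Doussal [10] for quadratic $\xi$, and by Fyodorov [9] for $p$-spin models in a Gaussian field. Fyodorov [9] lists the fluctuations of the number of critical points as an open problem. For quadratic $\xi$ the critical point equations reduce to one scalar equation. In that case the distribution was studied numerically in [16], and Kivimae [13] obtained the limit of the extreme critical values. That reduction is not available in higher degree, where to our knowledge only the means were known in the window.

In the trivial phase, sharp results are due to Belius, Černý, Nakajima and Schmidt [5], Auffinger, Ben Arous and Li [3], and Huang and Sellke [12]. The complexity of the spiked model was studied in [6, 19]. At zero field, the extremal process of pure models is Poisson [21]. The replica computation in [14] predicts that the quenched complexity of gradient systems vanishes cubically at the transition, which agrees with the scale $N^{-1/3}$. The Airy$_1$ process also governs the overlap of the critical Sherrington–Kirkpatrick model [8].

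We condition on one critical point, as Subag [20] does at zero field. The Kac–Rice formula then gives the joint intensity of the other critical points and the third derivatives at the first point. The main step is to show that this intensity determines the whole point process. We use sums weighted by the sign of the Hessian determinant, in the spirit of degree theory on Wiener space [22], and control them by the Gaussian rotation argument of Maurey and Pisier [17].

Section 2 derives Theorem 1.1 from three propositions, which are proved in Sections 3 and 4. Section 5 treats the spiked model. The appendices contain the covariance expansions and the random matrix estimates.

## 2. Proof of Theorem 1.1

We rescale so that $\xi''(1)=1$, and work with $f(\sigma)=-H_N(\sqrt N\sigma)/\sqrt N$ on the unit sphere. This is the restriction of a Gaussian polynomial on $\mathbb R^N$ with covariance $\xi_N(\sigma\cdot\sigma')$, where $\xi_N(t)=\xi(t)+h_N^2t$. Write $n=N-1$, $\delta=\delta_N$ and $\alpha=\xi_N'(1)=1+\delta$.

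Let $D$ denote Euclidean derivatives. Put $r(\sigma)=\sigma\cdot Df(\sigma)$, let $G(\sigma)$ be the restriction of $D^2f(\sigma)$ to $\sigma^\perp$, and set

$$A_\sigma=N^{1/6}\big(r(\sigma)-G(\sigma)\big).$$

The index of a critical point of $H_N$ is the number of negative eigenvalues of $A_\sigma$. Almost surely $f$ is a Morse function with a unique maximizer.

Our GOE matrices have variance $1$ off the diagonal and $2$ on it. Write the eigenvalues of an $N\times N$ GOE matrix as $r_j=2\sqrt N-N^{-1/6}x_j^N$, with $x^N_0<\dots<x^N_{n}$. Let $e$ be the last basis vector. Given this spectrum, let $Q_{N,\ell}$ be the law of $f$ conditioned on

$$Df(e)=r_\ell\, e,\qquad G(e)=\operatorname{diag}(r_j)_{j\ne\ell}.$$

For a nonnegative rotation invariant functional $\Psi$, the Kac–Rice formula gives

$$\mathbb E\sum_{\sigma\text{ critical of index }\ell}\Psi(f,\sigma)=\mathbb E\big[\mathsf w_N(r_\ell)\,Q_{N,\ell}(\Psi(f,e))\big],\tag{2.1}$$

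$$\mathsf w_N(r)=2\sqrt{\tfrac2{1+\alpha}}\;\alpha^{-n/2}\exp\Big(\frac{r^2}4-\frac{r^2}{2(1+\alpha)}\Big).\tag{2.2}$$

This is the computation of [2, 9]: the factor $|\det(r-G)|$ completes the Vandermonde determinant of $G$ to that of an $N\times N$ matrix. The constant can be read off from $\xi_N(t)=t^2/2$, which has two critical points of each index.

Taylor expansion gives $\mathsf w_N(2\sqrt N-N^{-1/6}x)\to2e^{-\kappa^3/24-\kappa x/2}$. By Lemma B.1(a), all moments of $\mathsf w_N(r_\ell)$ are bounded. Hence $\mathbb E\,\mathrm{Crt}_{N,\ell}$ converges to the right side of (1.4).

Under $Q=Q_{N,\ell}$ write $r=r_\ell$ and $A=A_e=\operatorname{diag}(a^N_1<\dots<a^N_n)$. Call a deterministic sequence of spectra *regular* if:

- **(R1)** The $x_j^N$ converge to distinct limits, so $a_i^N\to a_i\neq0$. Also $|a_i^N|\ge ci^{2/3}$ for all $i$ and all large $N$.
- **(R2)** $\operatorname{tr}A^{-1}-N^{1/3}$ converges to a number $\mathfrak s$.
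- **(R3)** If $z_N\to\infty$ and $z_N=o(N^{2/3})$, then $\limsup z_N^{-1/2}\big(\operatorname{tr}(A+z_N)^{-1}-N^{1/3}\big)\le-1$.
- **(R4)** The empirical law of the $r_j/\sqrt N$ tends to the semicircle law, and $\max_j|r_j|/\sqrt N\to2$.

By Lemma B.1(b), every subsequence has a further subsequence along which the GOE spectra can be coupled to be almost surely regular. Moreover $\mathfrak s$ is then a fixed function of $(x_j)$ and $\ell$. Our limits will not depend on the subsequence, so we use this coupling without further comment. In Propositions 2.1–2.3 we fix $\ell$ and a regular sequence, and work under $Q$.

Write $\sigma=qe+su$, with $q=\cos\varphi$, $s=\sin\varphi\geq0$ and $u$ a unit vector orthogonal to $e$. Put

$$y=\sqrt\theta N^{1/6}su\in\ell^2,\qquad\tau=|y|,\qquad F(\sigma)=\theta\sqrt N\big(f(e)-f(\sigma)\big).$$

**Proposition 2.1.** *The random variables $\sup_\sigma\big(\theta N^{1/3}|\sigma-e|^2-F(\sigma)\big)$ are tight.*

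Let $T$ be the restriction of $\theta^{-1/2}D^3f(e)$ to $e^\perp$, and let $g_i=(\theta+\delta/\alpha)^{-1/2}\partial_e\partial_if(e)$. Under $Q$ the vector $g$ is standard Gaussian. The tensor $T$ is centered Gaussian and independent of $g$, with $\mathbb E\,T[a,a,a]T[a',a',a']=6(a\cdot a')^3$. We realize the laws $Q$, for all $N$, on one space, so that these arrays are the corners of a single infinite array $\omega=(T,g)$. We call $\omega$ the *germ*.

A *neighbour* is a critical point $\sigma\ne e$ with $q>0$. Its *mark* is

$$(y,F,g_*,\mathfrak D_N)\in(\ell^2\setminus\{0\})\times\mathbb R^2\times\mathrm{Hol}(\mathbb C).$$

The number $g_*$ is defined by $r(\sigma)=r+\sqrt\theta\varphi g_*$. The entire function $\mathfrak D_N(z)$, defined in (3.7), is a nonzero real multiple of $e^{-zN^{1/3}}\det(B+z)$. Here $B=\mathcal JA_\sigma\mathcal J$ for a symmetric $\mathcal J$ with $\|\mathcal J^2-1\|=o(1)$. Only bounded values of $\tau$ will matter.

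Let $\Pi_N$ be the point process of marks, and let $\nu_N$ be the joint intensity

$$\nu_N(\Psi)=\mathbb E\sum_{\text{neighbours}}\Psi(\omega,\text{mark}).$$

A *test function* is a bounded continuous function that vanishes for large $|y|$. Germs carry the product topology.

**Proposition 2.2.** *There is a measure $\nu$, depending only on $\kappa$, $(a_i)$ and $\mathfrak s$, such that $\nu_N(\Psi)\to\nu(\Psi)\in\mathbb R$ for all test functions. Under $\nu$ the mark $(y,F,g_*,\mathfrak D)$ is a measurable function of $(\omega,y)$. The sets $\{\mathfrak D(0)=0\}$ and $\{F=t\}$, $t\in\mathbb R$, are $\nu$-null.*

**Proposition 2.3.** *Let $\chi\in C^1(\ell^2)$ have bounded gradient and support in $\{1/L\le|y|\le L\}$ for some $L$. Then*

$$X_N^\chi=\sum_{\text{neighbours}}\operatorname{sgn}\mathfrak D_N(0)\,\chi(y)$$

*converges in $L^1$ to a function of $\omega$.*

*Proof of Theorem 1.1, assuming Propositions 2.1–2.3.*

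**Step 1: convergence under $Q$.** Let $\Psi$ be a test function of the mark, and let $\eta>0$. By Proposition 2.2, $\Psi\operatorname{sgn}\mathfrak D(0)$ is a $\nu$-integrable function of $(\omega,y)$. It is therefore within $\eta$, in $L^1(\nu)$, of a finite sum $\sum_j\phi_j(\omega)\chi_j(y)$. We can take $\phi_j$ bounded and continuous, and $\chi_j$ as in Proposition 2.3. The sign is continuous $\nu$-almost everywhere, so

$$\limsup_N\mathbb E\Big|\Pi_N(\Psi)-\sum_j\phi_jX_N^{\chi_j}\Big|\le\limsup_N\nu_N\Big(\Big|\Psi\operatorname{sgn}\mathfrak D_N(0)-\sum_j\phi_j\chi_j\Big|\Big)\le\eta .$$

By Proposition 2.3, $\Pi_N(\Psi)$ converges in $L^1$ to a function of $\omega$. The intensities are tight on $\{|y|\le L\}$. Hence $\Pi_N$ converges in probability to a point process $\Pi=\Pi(\omega)$, which is characterized by

$$\mathbb E[\phi(\omega)\Pi(\Psi)]=\nu(\phi\Psi).\tag{2.3}$$

In particular $\Pi$ does not depend on $\xi$.

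**Step 2: removing the conditioning.** Apply (2.1) with $\ell=0$, inserting the indicator that $\sigma$ is the ground state. By Proposition 2.1, the set $\{F\le t\}$ lies in $\{q>0,\ \tau\le L\}$ with probability close to one when $L$ is large. Since $\nu(F=0)=0$, the indicator converges to $\mathbf 1\{\Pi(F<0)=0\}$.

Thus, under the original law, the marks of the other critical points with $F\le t$, seen from the ground state, converge in law. The limit is the restriction of $\Pi$ to $\{F\le t\}$ under the probability measure

$$2e^{-\kappa^3/24-\kappa x_0/2}\,\mathbf 1\{\Pi(F<0)=0\}\;d\mathbb P(x)\,d\mathbb P(\omega).\tag{2.4}$$

The rescaled energies are the values of $F$, and the rescaled distances are $|y-y'|+o(1)$.

The index of a neighbour is the number of positive zeros of $\mathfrak D_N$. All zeros are real and $\mathfrak D(0)\ne0$. By Hurwitz's theorem, the index converges unless a zero escapes to $+\infty$. For the points in question, $N^{1/6}(r(\sigma)-2\sqrt N)$ is tight. By (2.1), summed over $\ell$, the mean number of critical points with $N^{1/6}|r(\sigma)-2\sqrt N|\le L$ and $\lambda_{\min}(A_\sigma)<-R$ is at most

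$$C_L\,\mathbb E\big[\#\{j:|x_j^N|\le L\};\ x_0^N<L-R\big].$$

By Lemma B.1, this tends to zero as $R\to\infty$, uniformly in $N$. So no zero escapes, and the last assertion of the theorem follows.

**Step 3: fixed index.** Call a critical point *$L$-good* if the supremum in Proposition 2.1, with that point in place of $e$, is at most $L$. By (2.1) and Proposition 2.1,

$$\lim_{L\to\infty}\limsup_N\mathbb E\,\#\{\text{points of index }\ell\text{ that are not }L\text{-good}\}=0.\tag{2.5}$$

An $L$-good point has rescaled energy at most $L$. Step 2 therefore gives the convergence of $\mathcal C_{N,\ell}$.

Under $Q_{N,\ell}$ every $L$-good point has $F\le L$, so the number of such points is tight by Propositions 2.1 and 2.2. By (2.1), this says that the number of $L$-good points of index $\ell$ is uniformly integrable under the original law. By (2.5), so is $\mathrm{Crt}_{N,\ell}$. This completes (1.4).

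Finally, $\nu$ puts no mass on $F=0$ or $y=0$. So, by (2.1), the mean number of points of index $\ell$ that have another critical point within $\eta$ in rescaled energy or distance tends to zero as $N\to\infty$ and then $\eta\to0$. ∎

*Proof of Corollary 1.3, assuming Theorem 1.2.* Put $\pi(\kappa)=\mathbb P(\mathcal N_0(\kappa)=1)$, and note that $\mathcal N_0\geq1$. For $\kappa\le0$, Jensen's inequality and $\mathbb Ex_0>0$ give $\mathbb E\mathcal N_0\ge2$. For $\kappa>0$, the Morse inequalities give $\mathcal N_0-1\ge\mathcal N_1-\mathcal N_2$, and the right side has positive mean by (1.4). Hence $\pi(\kappa)<1$.

The Tracy–Widom density is asymptotic to $e^{-2t^{3/2}/3}/(4\sqrt\pi\,t^{1/4})$ as $t\to+\infty$. As in [9, 10], Laplace's method then gives $\mathbb E\mathcal N_0\to1$ as $\kappa\to+\infty$. ∎

## 3. The intensity of the neighbours

In this section we prove Propositions 2.2 and 2.3. We begin by describing $\nu$.

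Let $w=(w_i)_{i\ge1}$ be independent standard Gaussians, and let $g_*\in\mathbb R$. Put

$$Y=(w_i/a_i)_{i\geq1},\qquad u=\frac Y{|Y|},\qquad\tau=\frac2{\sqrt3|Y|},\qquad\Xi=\mathfrak s+\sum_i\frac{w_i^2-1}{a_i},$$

$$\Lambda=\frac{3\tau}2\Big(\Xi+\frac{\tau^2}2-\frac\kappa6\Big),\qquad\Theta=\tau\Big(\Xi+\frac{3\tau^2}8\Big),\qquad\hat w=\frac{2w}{\sqrt3}-\Theta u,$$

$$\mathcal E=-\frac{\kappa^2\tau^2}{32}-\frac{\kappa\tau^4}{64}-\frac{13\tau^6}{512}+\tau g_*\Big(\frac\kappa4+\frac{7\tau^2}{16}\Big)-\frac{g_*^2}2+\frac{3\Theta^2}8-\frac{(\Lambda+3g_*)^2}{12}.\tag{3.1}$$

Given $u$, let $(T^\circ,g^\circ)$ be a germ conditioned on $g^\circ\cdot u=0$ and $T^\circ[u,u,\cdot]=g^\circ$. Define $\omega=(T,g)$ by

$$\begin{aligned}T&=T^\circ+(\Lambda+3g_*)u^{\otimes3}+u\otimes u\otimes\hat w+u\otimes\hat w\otimes u+\hat w\otimes u\otimes u,\\ g&=g^\circ+\big(g_*-\kappa\tau/4-\tau^3/16\big)u-\hat w/2 .\end{aligned}\tag{3.2}$$

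Put $y=\tau u$ and $F=\tau^3\Lambda/12$. In Step 3 below we construct $\mathfrak D$ as a function of $w$, $g_*$ and the restriction of $T^\circ[u,\cdot,\cdot]$ to $u^\perp$. Then $\nu$ is the image, under $(\omega,y,F,g_*,\mathfrak D)$, of

$$(4\pi)^{-1/2}e^{\mathcal E}\,|\mathfrak D(0)|\;d\mathbb P(w)\,dg_*\,d\mathbb P(T^\circ,g^\circ\mid u).\tag{3.3}$$

We need two lemmas. Let $\mathbb G$ be an infinite GOE matrix. It is the isonormal process on the space $\mathcal H$ of symmetric Hilbert–Schmidt matrices, with inner product $\frac12\operatorname{tr}XX'$. For a polynomial $\Phi(X)=\sum_j\langle\Phi_j,X^{\otimes j}\rangle$ with symmetric kernels, let $:\!\Phi(\mathbb G)\!:$ denote its Wick ordering, and put

$$\|\Phi\|_t^2=\mathbb E\,|\!:\!\Phi(t\mathbb G)\!:\!|^2=\sum_jj!\,t^{2j}\|\Phi_j\|^2 .$$

Let $\mathcal F$ be the completion for all these norms, $t>0$. The last expression shows that the $\mathcal H$-valued gradient is continuous for this family of norms. So are directional derivatives and compositions with bounded operators, jointly in the direction or the operator.

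**Lemma 3.1.** *Let $\Phi_{N,\zeta}(X)=e^{-\zeta N^{1/3}}\det(A+\zeta+X)/\det A$, where only the $n\times n$ corner of $X$ is used. Then $\|\Phi_{N,\zeta}\|_t\le C_te^{C|\zeta|^{3/2}}$. Moreover $\Phi_{N,\zeta}$ converges in $\mathcal F$, locally uniformly in $\zeta\in\mathbb C$, to a limit that depends only on $(a_i)$ and $\mathfrak s$.*

*Proof.* We omit the superscript $N$ on $a_i$. Expanding in principal minors,

$$\Phi_{N,\zeta}(X)=e^{-\zeta N^{1/3}}\sum_{I\subset\{1,\dots,n\}}\det X_I\prod_{i\in I}a_i^{-1}\prod_{i\notin I}(1+\zeta/a_i).$$

The variables $:\!\det\mathbb G_I\!:$ contain different monomials, so they are orthogonal. The second moment of each is $\sum_\pi2^{\mathrm{cycles}(\pi)}=(|I|+1)!$, where the sum is over permutations of $I$. Therefore

$$\|\Phi_{N,\zeta}\|_t^2=e^{2\operatorname{Re}\zeta\,(\operatorname{tr}A^{-1}-N^{1/3})}\int_0^\infty\varrho e^{-\varrho}\prod_i\Big(\Big|1+\frac\zeta{a_i}\Big|^2+\frac{\varrho t^2}{a_i^2}\Big)e^{-2\operatorname{Re}\zeta/a_i}\,d\varrho .$$

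With $R^2=|\zeta|^2+\varrho t^2$, the $i$th factor is at most $\exp\min(R^2/a_i^2,4R/|a_i|)$. By (R1), the product is at most $Ce^{CR^{3/2}}$. This gives the bound.

By (R1) and (R2), each coefficient in the expansion converges. By dominated convergence, the norms converge to the norm of the limiting series. So the convergence is strong. It is locally uniform in $\zeta$ by analyticity. ∎

Put $Y_N=A^{-1}w$ and $\Xi_N=w\cdot A^{-1}w-N^{1/3}$, using the first $n$ coordinates of $w$. By (R1) and (R2), $Y_N\to Y$ and $\Xi_N\to\Xi$ in $L^2$.

**Lemma 3.2.** *For $0<c_1<1/2$ and $c>0$, the expectation $\mathbb E\big[\exp(c_1\Xi_N^2/|Y_N|^2);\,|Y_N|\ge c\big]$ is bounded for large $N$.*

*Proof.* Write $1/(4c_1)=1/2+2\eta$. On the event in question,

$$e^{c_1\Xi_N^2/|Y_N|^2}=C|Y_N|\int e^{t\Xi_N-(1/2+2\eta)t^2|Y_N|^2}dt\le C\int e^{-\eta c^2t^2}|Y_N|\,e^{t\Xi_N-(1/2+\eta)t^2|Y_N|^2}dt.$$

The last exponential tilts $w_i$ to a centered Gaussian of inverse variance

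$$p_i=1-2t/a^N_i+(1+2\eta)(t/a^N_i)^2\ge2\eta/(1+2\eta).$$

The tilted mean of $|Y_N|$ is therefore bounded. The total mass is $e^{-tN^{1/3}}\prod_ip_i^{-1/2}$, which is at most $Ce^{C|t|^{3/2}}$ as in the previous proof. So the integral over $t$ is bounded. ∎

*Proof of Proposition 2.2.* Fix $L$ and restrict to $0<\tau\le L$. All error terms are uniform in this range. We use the functions $\rho,V,v,J,V_\pm,\mu,\Gamma_1$ of $\varphi$ from Appendix A. The small parameter there is $b=\theta(1-q)=(1+o(1))N^{-1/3}\tau^2/2$.

**Step 1: coordinates.** Fix $u$, and let $P$ be the projection onto $\{e,u\}^\perp$. Along the circle $\sigma(\varphi)=e\cos\varphi+u\sin\varphi$, put

$$S(\varphi)=f(\sigma(\varphi)),\quad r(\varphi)=r(\sigma(\varphi)),\quad W(\varphi)=PDf(\sigma(\varphi)),\quad G^\perp(\varphi)=PD^2f(\sigma(\varphi))P.$$

Before conditioning, $W$, $G^\perp$ and the restriction of $f$ to the plane of $e,u$ are independent. The covariance of $W$ is $\xi_N'(\cos(\varphi-\varphi'))$ times the identity. That of $G^\perp$ is $\xi''(\cos(\varphi-\varphi'))$ times the GOE covariance.

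The point $\sigma=\sigma(\varphi)$ is critical exactly when $S'(\varphi)=0$ and $W(\varphi)=0$. Its spherical Hessian has blocks $S''(\varphi)$, $W'(\varphi)$ and $G^\perp(\varphi)-r(\varphi)$. We view it as a matrix on $e^\perp$ by identifying $\sigma'(\varphi)$ with $u$.

Let $\hat A=N^{-1/6}A$ and $\hat a=u\cdot\hat Au$. The law $Q$ prescribes

$$r(0)=r,\quad S'(0)=0,\quad S''(0)=-\hat a,\quad W(0)=0,\quad W'(0)=-P\hat Au,\quad G^\perp(0)=r-P\hat AP.$$

Under $Q$, the vector $W(\varphi)$ has mean $-\rho sP\hat Au$ and covariance $V$ times the identity. Define

$$w=\beta\hat Au,\qquad\beta=\rho s/\sqrt V=\sqrt{(1-v)/v}.$$

The density of $W(\varphi)$ at zero is $(2\pi V)^{-(n-1)/2}\exp(-|w|^2/2+\beta^2\hat a^2/2)$. For small $\varphi$ the function $\beta$ is strictly decreasing, so $w$ is a coordinate for $\sigma$. By (A.1),

$$u=\frac{Y_N}{|Y_N|},\qquad\tau=\frac{2+o(1)}{\sqrt3|Y_N|},\qquad\hat a=\frac v{1-v}\big(\sqrt N+N^{1/6}\Xi_N\big).\tag{3.4}$$

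**Step 2: the plane of $e$ and $u$.** Put $\tilde r=r+\sqrt\theta\varphi g_*$. First condition the planar field only on $S'(0)=S'(\varphi)=0$, $r(0)=r$ and $r(\varphi)=\tilde r$. Write it as $f^*+f^\circ$, where $f^*$ is the conditional mean when $r=\tilde r=2\sqrt N$. Then $f^\circ$ is the planar field conditioned on

$$\Big(r(0),\ \frac{r(\varphi)-r(0)}\varphi,\ S'(0),\ \frac{S'(\varphi)-S'(0)}\varphi\Big)=\big(O(N^{-1/6}),\ \sqrt\theta g_*,\ 0,\ 0\big).$$

The planar field is a Gaussian vector of fixed dimension. As $\varphi\to0$, these four functionals converge to the nondegenerate vector $(r,r',S',S'')(0)$. The variable $T[u,u,u]$ has variance $6$ and is independent of that vector. When $S'(0)=0$ we have $S'''(0)=\sqrt\theta\,T[u,u,u]-3r'(0)$.

Let $S^\circ$ be the restriction of $f^\circ$ to the circle, and define $\Lambda_N$ by $-(S^\circ)''(0)=\sqrt\theta\varphi\Lambda_N/2$. Since $(S^\circ)'$ vanishes at $0$ and $\varphi$, Taylor's formula shows that each of

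$$(S^\circ)'''(0),\qquad2(S^\circ)''(\varphi)/\varphi,\qquad12\big(S^\circ(0)-S^\circ(\varphi)\big)/\varphi^3$$

equals $\sqrt\theta\Lambda_N+O(\varphi\|f^\circ\|)$. Thus $\Lambda_N$ is Gaussian with mean $-3g_*+o(1+|g_*|)$ and variance $6+o(1)$.

Now impose the remaining condition $S''(0)=-\hat a$. By Lemma A.1 and (3.4), it fixes

$$\Lambda_N=\frac{2(\hat a-\sqrt N\mu)}{\sqrt\theta\varphi}=\frac{3\tau}2\Big(\Xi_N+\frac{\tau^2}2-\frac\kappa6\Big)+o(\tau+\tau|\Xi_N|).\tag{3.5}$$

After this conditioning, $\|f^\circ\|=O(1+|g_*|+|\Lambda_N|)$ in $L^2$. Since $f^*(e)=f^*(\sigma)$, we obtain $F\to\tau^3\Lambda/12$. The contributions of $f^\circ$ to $T[u,u,u]$ and to $g\cdot u$ tend to $\Lambda+3g_*$ and to $g_*$.

**Step 3: the Hessian at $\sigma$.** We have $G^\perp(\varphi)=\rho G^\perp(0)+\sqrt{1-\rho^2}\,G'$, with an independent GOE matrix $G'$.

Given $W(0)=W(\varphi)=0$, corresponding coordinates of $W'(0)$ and $W'(\varphi)$ have variance $v$ and some correlation $\gamma$. By the trapezoid rule, their sum has variance $O(\varphi^4)$. So $\gamma=-1+O(\varphi^2)$.

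Put $\mathcal J=\rho^{-1/2}(P+\rho\gamma^{-1}uu^{\mathsf T})$ and $B=\mathcal JA_\sigma\mathcal J$. Then $\det A_\sigma=\rho^{n-2}\gamma^2\det B$, and

$$B=A+(t^2N^{1/3}+c_*)P+(t_1^2N^{1/3}+d_*)uu^{\mathsf T}+\mathcal L\mathbb G,\tag{3.6}$$

where $\mathcal LX=tPXP+t_1(uu^{\mathsf T}XP+PXuu^{\mathsf T})$ and $P\mathbb GP=-G'$. The coefficients are

$$t^2=N^{1/3}(\rho^{-2}-1)=\tau^2+o(1),\qquad t_1^2=N^{1/3}(\gamma^{-2}-1)v=o(1),$$

$$c_*=N^{1/6}(\tilde r/\rho-r)-t^2N^{1/3}=\tau g_*-\tau^4/4+o(1+|g_*|),$$

$$d_*=N^{1/6}\gamma^{-2}\big[\rho(-S''(\varphi)-v\sqrt N)-\gamma^2(\hat a-v\sqrt N)-(1-\rho)v\sqrt N\big].$$

By Step 2 and (A.2), $d_*=-\tau\Lambda_N-3\tau^4/8+o(1+|g_*|+|\Lambda_N|)$ in $L^2$. It is independent of $\mathbb G$. Define

$$\mathfrak D_N(z;X)=\frac{\det(B+z+X)}{\det A}\exp\big(-(c_*+z)N^{1/3}-t^2N^{2/3}/2\big),\qquad\mathfrak D_N(z)=\mathfrak D_N(z;0).\tag{3.7}$$

Let $Z$ be a standard Gaussian, and let $\partial_u$ be the derivative in the direction $uu^{\mathsf T}$. For every symmetric matrix $K$,

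$$\mathbb E\det(K+\mathcal L\mathbb G)=\mathbb E_Z\big[(1-t_1^2\partial_\zeta\partial_u)\det(K+\zeta P)\big]_{\zeta=itZ}.$$

Indeed, averaging over the random row subtracts $t_1^2$ times the trace of the adjugate of the $P$-block. In that block, nonprincipal GOE minors have mean zero, and principal minors of size $j$ have mean $\mathbb E(iZ)^j$.

Any polynomial in a Gaussian vector is the Wick ordering of its convolution with the law of that vector. We apply this to (3.6), use that the determinant is affine in the direction $uu^{\mathsf T}$, and shift the contour of $Z$ by $itN^{1/3}$. All the large terms cancel, and we obtain

$$\mathfrak D_N(z;X)=\mathbb E_Z:\!\big[\big(1+(d_*+z-\zeta)\partial_u-t_1^2\partial_\zeta\partial_u\big)\Phi_{N,\zeta}\big](X+\mathcal L\mathbb G)\!:\,,\qquad\zeta=c_*+z+itZ.\tag{3.8}$$

Fix $g_*$ and $w$, passing to a subsequence along which $(Y_N,\Xi_N)$ converges almost surely. By Lemma 3.1, $\mathfrak D_N(z)$ converges in $L^2$, locally uniformly in $z$. We define $\mathfrak D$ to be the limit. It is given by (3.8), with $X=0$, $t=\tau$, $t_1=0$ and the limiting values of $\Phi_{N,\zeta}$, $c_*$ and $d_*$.

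The gradient $\mathfrak A_N=\nabla_X\mathfrak D_N(0;0)=2\mathfrak D_N(0)B^{-1}$ converges in $L^2(\mathcal H)$ as well. Moreover

$$\|\mathfrak D_N(0)\|_{L^2}+\|\mathfrak A_N\|_{L^2(\mathcal H)}\le C(1+|\Lambda_N|)e^{C|g_*|^{3/2}}.\tag{3.9}$$

**Step 4: the Kac–Rice integrand.** Let $\mathsf p$ be the $Q$-density of $(S'(\varphi),r(\varphi))$ at $(0,\tilde r)$. The surface element is $s^{n-1}d\varphi\,du$, and $dw=|\det\hat A|\beta^{n-1}d\beta\,du$. The Kac–Rice formula [4, Chapter 6] therefore expresses $\nu_N$ as the conditional law of Steps 2 and 3, weighted by

$$\sqrt{2\pi\theta}\,\varphi\,\frac{\gamma^2}\rho\Big|\frac{d\varphi}{d\beta}\Big|\,\mathsf p\,\exp\Big(\frac{\beta^2\hat a^2}2+\sqrt N\Big(\frac{\tilde r}\rho-r\Big)-\frac{N(1-\rho^2)}{2\rho^2}\Big)|\mathfrak D_N(0)|\;d\mathbb P(w)\,dg_*.$$

We have $|d\varphi/d\beta|\sim\sqrt{3\theta}\,\varphi^2/2$. By the Taylor expansions in Step 2, the normalizing constant of $\mathsf p$ is asymptotic to $(\sqrt6\,\pi\theta\varphi^3)^{-1}$. So the weight is $(4\pi)^{-1/2}e^{\mathcal E_N+o(1)}|\mathfrak D_N(0)|$, where $\mathcal E_N$ is the displayed exponent plus the exponent of $\mathsf p$.

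Use Bayes' rule to condition on $S''(0)$ last. Before conditioning, $r(0)+S''(0)$ has variance $2$ and is independent of $(r(0),S'(0))$. Thus the exponent of $\mathsf p$ is

$$-\frac{(r+\tilde r)^2}{4V_+}-\frac{(r-\tilde r)^2}{4V_-}+\frac{r^2}{2(1+\alpha)}+\frac{(r-\hat a)^2}4-\frac{(\Lambda_N+3g_*)^2}{12}+o(1+g_*^2+\Lambda_N^2).$$

The second term is $-(1+o(1))g_*^2/2$. Completing the square gives

$$\frac{\beta^2\hat a^2}2+\frac{(r-\hat a)^2}4=\frac{2-v}{4v}\Big(\hat a-\frac{vr}{2-v}\Big)^2+\frac{r^2}4\Big(1-\frac v{2-v}\Big).$$

By (3.4), the first term on the right is $\frac38\tau^2(\Xi_N+\frac38\tau^2)^2+o(1+\tau^2\Xi_N^2)$. The terms not yet treated are

$$-\frac{(r+\tilde r)^2}{4V_+}+\frac{r^2}{2(1+\alpha)}+\frac{r^2}4\Big(1-\frac v{2-v}\Big)+\sqrt N\Big(\frac{\tilde r}\rho-r\Big)-\frac{N(1-\rho^2)}{2\rho^2}.$$

This is a quadratic polynomial in $(r,\tilde r)$ with bounded second derivatives. At $r=\tilde r=2\sqrt N$ its value is $N\Gamma_1$. By (A.1), its derivatives there in $\tilde r$ and in $r$ are $\pm\sqrt N(\delta/4+7b/8)+O(N^{-1/6})$, respectively. Using (A.3), we conclude that

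$$\mathcal E_N=\mathcal E(\tau,\Xi_N,g_*)+o(1+g_*^2+\tau^2\Xi_N^2),\tag{3.10}$$

where $\mathcal E$ is the function in (3.1).

**Step 5: the germ.** For $x\perp e$, the $Q$-covariances of $T$ and $g$ with $f(qe+x)$ are

$$\theta^{-1/2}\xi'''(q)\,x^{\otimes3}\qquad\text{and}\qquad(\theta+\delta/\alpha)^{-1/2}\big(q\xi''(q)-\xi_N'(q)/\alpha\big)\,x .$$

The contributions of $f^*$ and of the condition $W(\varphi)=0$ to the mean of the germ are the derivatives of these expressions at $\sigma$ in the directions $\varpi$ (Lemma A.1) and $Pw/\sqrt V$. Since $s\,w\cdot u/\sqrt V=(\sqrt N+N^{1/6}\Xi_N)/\rho$, the sum of these directions is

$$-\frac{2\sqrt NJ}{V_+}\,e+\frac w{\sqrt V}+\frac1s\Big(\frac{2\sqrt N(1+qJ)}{V_+}-\frac{\sqrt N+N^{1/6}\Xi_N}\rho\Big)u .$$

By (A.1), $2(1+qJ)/V_+-1/\rho=-3b/4+O(N^{-2/3})$. So $\sqrt\theta s^2$ times the part orthogonal to $e$ converges coordinatewise to $\hat w$. Also, $\sqrt\theta s$ times the $e$-component converges to $-\kappa\tau/4-\tau^3/16$. With the contribution of $f^\circ$ from Step 2, this gives the means in (3.2).

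Under $Q$, each coordinate of the centered vector $W(\varphi)$ equals the corresponding coordinate of $\frac12\sqrt\theta\varphi^2P(T[u,u,\cdot]-g)$, up to $o(\varphi^2)$ in $L^2$. Hence the conditional covariances converge to those of $(T^\circ,g^\circ)$. The entries of $G'$ have correlation tending to one with those of $T[u,P\cdot,P\cdot]$. So the germ and the mark converge jointly in law, with $P\mathbb GP=-T^\circ[u,P\cdot,P\cdot]$ in the limit.

**Step 6: conclusion.** The quadratic part of $\mathcal E$ in $(\tau\Xi,g_*)$ is

$$\tfrac38\tau^2\Xi^2-\tfrac12g_*^2-\tfrac1{12}\big(\tfrac32\tau\Xi+3g_*\big)^2 .$$

Its maximum over $g_*$ is $\frac3{10}\tau^2\Xi^2=\frac25\Xi^2/|Y|^2$. By (3.10), for large $N$ the product of $e^{\mathcal E_N}$ and the bound (3.9) is at most

$$C\exp\big(0.45\,\Xi_N^2/|Y_N|^2-cg_*^2\big).\tag{3.11}$$

This is uniformly integrable on $\{\tau\le L\}$ by Lemma 3.2. Hence $\nu_N\to\nu$.

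Under $\nu$, the position $y$ determines $w_i=2a_iy_i/(\sqrt3|y|^2)$, and so $\Xi$, $\Lambda$ and $\hat w$. By (3.2),

$$g_*=\kappa\tau/4+\tau^3/16+\lim_{M\to\infty}\sum_{i\le M}u_i(g_i+\hat w_i/2).$$

Then (3.2) determines $T^\circ$, and therefore $\mathfrak D$. So the mark is a function of $(\omega,y)$.

The set $\{\mathfrak D(0)=0\}$ is null by (3.3). The set $\{F=t\}$ is null because $F$ is a nonconstant rational function of $w_1$ when the other coordinates are fixed. ∎

*Proof of Proposition 2.3.* Let $R=F-\mathbb EF$. Let $\omega_{\le M}$ consist of the entries of the germ with all indices at most $M$. Put $R_M=\mathbb E[R\mid\omega_{\le M}]$ and $R_M^\perp=R-R_M$. Taylor expansion in $q$ shows that, for $|y|\le L$ and any vector $\mathbf a$,

$$\nabla R(y)\cdot\mathbf a=-\tfrac12T[y,y,\mathbf a]+\tfrac12|y|^2g\cdot\mathbf a+(y\cdot\mathbf a)(g\cdot y)+O_{L^2}(N^{-1/6}|\mathbf a|).$$

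If $P_{>M}$ is the projection onto the coordinates beyond $M$, it follows that

$$\|\nabla R_M^\perp(y)\cdot\mathbf a\|_{L^2}\le C|P_{>M}\mathbf a|+C|\mathbf a|\big(|P_{>M}u|+N^{-1/6}\big).\tag{3.12}$$

Let $\tilde R$ be an independent copy of $R$, and let $\eta\in(0,1)$. For $t\in[0,\pi/2]$, put

$$F_t=\mathbb EF+\cos(\eta t)R_M+\sin(\eta t)\tilde R_M+\cos(t)R_M^\perp+\sin(t)\tilde R_M^\perp .$$

Each $F_t$ has the law of $F$. The derivative $\partial_tF_t$ is independent of $F_t$ and has the law of $\eta R_M+R_M^\perp$.

Near the support of $\chi$, the gradient $\nabla F_t(y)$ is a nondegenerate Gaussian vector. By Bulinskaya's lemma [4, Chapter 6], zero is almost surely a regular value of $(t,y)\mapsto\nabla F_t(y)$. The zero set is thus an analytic curve, which we orient so that $dt$ has the sign of $\det\nabla^2F_t/\det A$.

By Stokes' formula, $X_N^\chi(F_{\pi/2})-X_N^\chi(F_0)$ is the integral of $d\chi$ over this curve. Components on which $t$ is constant contribute nothing. On the others, $dy/dt=-(\nabla^2F_t)^{-1}\nabla\partial_tF_t$ except at isolated points. Therefore

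$$\mathbb E\big|X_N^\chi(F_{\pi/2})-X_N^\chi(F_0)\big|\le C\,\mathbb E\sum_{\text{neighbours}}\Big(|P_{>M}\mathbf a|+|\mathbf a|\big(\eta+|P_{>M}u|+N^{-1/6}\big)\Big),\tag{3.13}$$

where $\mathbf a=(\nabla^2F)^{-1}\nabla\chi(y)$ and we have used (3.12).

The matrix $(\nabla^2F)^{-1}$ is $B^{-1}$ multiplied on both sides by a bounded combination of $1$ and $uu^{\mathsf T}$. In the Kac–Rice formula, the weight $|\mathfrak D_N(0)|$ turns $B^{-1}$ into $\pm\mathfrak A_N/2$. So (3.13) is at most

$$C\int_{\tau\le L}e^{\mathcal E_N}\,\mathbb E\Big[\|P_{>M}\mathfrak A_N\|_{\rm HS}+\|\mathfrak A_N\|_{\rm HS}\big(\eta+|P_{>M}u|+N^{-1/6}\big)\Big]d\mathbb P(w)\,dg_* .$$

The matrices $\mathfrak A_N$ converge in $L^2(\mathcal H)$, and (3.11) gives uniform integrability. Hence this bound tends to zero as $N\to\infty$, then $M\to\infty$ and $\eta\to0$.

The field $F_{\pi/2}$ depends on $F_0$ only through $\omega_{\le M}$. Let $\mathsf k$ be the Mehler kernel with correlation $\cos(\eta\pi/2)$, taken relative to the Gaussian law of $\omega_{\le M}$. Then

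$$\mathbb E\big[X_N^\chi(F_{\pi/2})\mid F_0\big]=\int\mathsf k(\omega_{\le M},\omega'_{\le M})\operatorname{sgn}\mathfrak D_N(0)\,\chi(y)\,d\nu_N(\omega',\text{mark}).$$

The map $\omega'\mapsto\mathsf k(\cdot,\omega'_{\le M})$ is bounded and continuous into $L^1$. By Proposition 2.2, the right side converges in $L^1$ for fixed $M$ and $\eta$. It differs from $X_N^\chi$ in $L^1$ by at most (3.13). So $X_N^\chi$ is Cauchy in $L^1$, and its limit is a function of $\omega$. ∎

## 4. Localization near a critical point

*Proof of Proposition 2.1.* We use the notation of Appendix A. Under $Q$,

$$f(\sigma)-f(e)=\frac{\alpha(q\tilde q-1)}{1+\alpha}\,r+\frac{\rho s^2}2\,u\cdot G(e)u+R(\varphi,u),$$

where $R$ is centered. Its covariance has the form $\sum_jc_j(\varphi,\varphi')(u\cdot u')^j$, with positive semidefinite kernels $c_j$ and $\sum_jjc_j(\varphi,\varphi)=s^2V$.

Let $\tilde R$ be an independent copy of $R$, let $u_0$ be a fixed unit vector, and let $w$ be an independent standard Gaussian vector. By $1-t^j\le j(1-t)$ and the Cauchy–Schwarz inequality, the increments of $R$ have variance at most those of

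$$s\sqrt V\,w\cdot u+\tilde R(\varphi,u_0).\tag{4.1}$$

The Sudakov–Fernique inequality holds for processes with equal means [1, Theorem 2.2.3]. So we may replace $R$ by (4.1) when bounding an expected supremum. Fix a small $\varphi_0>0$.

**The region $\varphi\ge\varphi_0$.** By (R4) and a Lagrange multiplier bound,

$$N^{-1/2}\sup_u\big(\tfrac12c_1\,u\cdot G(e)u+c_2\,w\cdot u\big)\le\sqrt{c_1^2+c_2^2}+o(1)$$

in $L^1$, uniformly for bounded $c_1,c_2$. Thus the expected supremum of $(f(\sigma)-f(e))/\sqrt N$ over the region is at most

$$\sup_{\varphi\ge\varphi_0}\Big(q\tilde q+\sqrt{(1-q^2)(1-\tilde q^2)}-1\Big)+o(1),$$

evaluated at $\delta=0$. The expression in parentheses is negative unless $\tilde q=q$.

At $\delta=0$, the difference $\tilde q-q$ is a nonzero, nonnegative combination of the functions $q^{p-1}-1+(p-1)(1-q)$ with $p\ge3$. These are positive on $[-1,1)$. By Gaussian concentration, $F\ge cN$ throughout the region with probability tending to one.

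**The region $\varphi\le\varphi_0$.** Choose $z_0\geq1$ with $A+z_0\ge1$ for large $N$. For $z\ge z_0$, completing the square gives

$$\theta\sqrt N\sup_u\Big(-\frac{\rho s^2}2u\cdot\hat Au+s\sqrt V\,w\cdot u\Big)\le\frac{\rho\tau^2z}2+\frac{\theta N^{2/3}V}{2\rho}\,w\cdot(A+z)^{-1}w .$$

The variable $Z_1=\sup_{z\ge z_0}|w\cdot(A+z)^{-1}w-\operatorname{tr}(A+z)^{-1}|$ has bounded moments. Indeed, by (R1), the $z$-derivative of the difference is $O(z^{-5/4})$ in every $L^p$.

The function $\tilde R(\cdot,u_0)$ is a Gaussian trigonometric polynomial of fixed degree that vanishes at $0$ together with its first two derivatives. So $\theta\sqrt N|\tilde R(\varphi,u_0)|\le\tau^3Z_2$, where $Z_2$ has bounded moments.

The total coefficient of $r$ is $O((1-q)^2)$, so replacing $r$ by $2\sqrt N$ costs $O(\tau^2)$. The comparison process for $-F$ is therefore at most

$$\theta N\Gamma_2+\frac{\rho\tau^2z}2+\frac{\theta N^{2/3}V}{2\rho}\big(\operatorname{tr}(A+z)^{-1}-N^{1/3}+Z_1\big)+\tau^3Z_2+C\tau^2 .$$

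Take $z=z_0+9\tau^4/64$. By (R2) and (R3), for each $\eta>0$ we have $\operatorname{tr}(A+z)^{-1}-N^{1/3}\le-(1-\eta)\sqrt z+C$ throughout the region, provided $\varphi_0$ is small and $N$ is large. By (A.1) and (A.4), the coefficient of $\tau^6$ is then as close as we wish to

$$\frac1{16}+\frac9{128}-\frac9{64}=-\frac1{128}.$$

After adding $\theta N^{1/3}|\sigma-e|^2\le2\tau^2$, we obtain the upper bound $-\tau^6/200+C(1+\tau^4)(1+Z_1+Z_2)$. Its supremum over $\tau$ has bounded expectation. The supremum in the proposition, restricted to this region, is nonnegative, so Markov's inequality finishes the proof. ∎

## 5. Proof of Theorem 1.2

We keep the normalization $\xi''(1)=1$. Let $f_0$ be the rescaled Hamiltonian without signal, and put $\mathbf v=\mathbf v_0/\sqrt N$, $m=\sigma\cdot\mathbf v$ and $U(m)=\lambda_Nm^k/k$. The spiked model is $f_0+\sqrt NU(m)$, and $U''(m_c)\to k-1$.

By the implicit function theorem, the equations

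$$h_N=U'(m_N),\qquad m_N=h_N/\sqrt{\alpha_0+h_N^2}$$

have a solution near $h_N=m_N=m_c$. The choice of $\lambda_N$ gives $\alpha:=\alpha_0+h_N^2=1+\delta_N+O(\delta_N^2)$. So the field model of strength $h_N$ has parameter $\kappa$.

Put $f_h=f_0+\sqrt Nhm$. By rotation invariance we can realize the field model as $f_{\mathbf h}$, where $\mathbf h=h_N|\mathbf g|/\sqrt N$ is independent of $f_0$. Let $I_L=\{h:|h-h_N|\le LN^{-1/2}\}$. We need two propositions, whose proofs follow that of the theorem.

**Proposition 5.1.** *In the spiked model, $\mathbb E\,\mathrm{Crt}_{N,\ell}$ converges to the right side of (1.4).*

**Proposition 5.2.** *Fix $\ell$ and $L$. The critical points of $f_{\mathbf h}$ of index at most $\ell$ satisfy $m=m_N+O_{\mathbb P}(N^{-1/2})$. On the event $\mathbf h\in I_L$, outside a set of vanishing probability, each extends to a smooth branch $\sigma(h)$, $h\in I_L$, of nondegenerate critical points of $f_h$. Along each branch, with a dot denoting $d/dh$,*

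$$\int_{I_L}|\dot\sigma|\,dh=o(N^{-1/6}),\qquad\int_{I_L}|\dot m-\alpha_0|\,dh=o(N^{-1/2}).$$

*Proof of Theorem 1.2.* A point $\sigma(h)$ on a branch is critical for the spiked model when $h=U'(m(h))$. Up to $o(N^{-1/2})$, the function $h-U'(m(h))$ is affine, with slope $1-(k-1)\alpha_0>0$ and value $O_{\mathbb P}(N^{-1/2})$ at $\mathbf h$. For large $L$, with probability close to one, it has a zero $h^*\in I_L$ at which its derivative $1-U''\dot m$ is nonnegative.

At this point the Hessians of the spiked model and of $f_{h^*}$ differ by a matrix of rank at most one. The ratio of their determinants is $1-U''\dot m$. The spiked model is almost surely Morse, so the ratio is positive and the indices agree. Different branches give different points.

We thus have, with probability tending to one, an index-preserving injection from the critical points of index at most $\ell$ of the field model to those of the spiked model. The former counts are uniformly integrable, and by Proposition 5.1 the means have the same limits. So the injection is a bijection with probability tending to one. It changes rescaled distances by $o(1)$.

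To compare energies, we first show that any two branches satisfy $m(\mathbf h)-m'(\mathbf h)=o_{\mathbb P}(N^{-1/2})$. Let $\mathbf h'$ be an independent strength for the field model with parameter $h_N+KN^{-1/2}$, which has the same $\kappa$. By Theorem 1.1, the difference $\sqrt N(f_h(\sigma(h))-f_h(\sigma'(h)))$ is tight at both $h=\mathbf h$ and $h=\mathbf h'$, with asymptotic bounds independent of $K$. Since $\frac d{dh}f_h(\sigma(h))=\sqrt Nm(h)$, these two values differ by

$$N(\mathbf h'-\mathbf h)\big(m(\mathbf h)-m'(\mathbf h)\big)+o_{\mathbb P}(1).$$

Here $\sqrt N(\mathbf h'-\mathbf h)=K+O_{\mathbb P}(1)$. Letting $K\to\infty$ proves the claim. It follows that the values $h^*$ of different branches also agree up to $o_{\mathbb P}(N^{-1/2})$.

The bijection changes $\sqrt Nf$ by

$$N\big(U(m(\mathbf h))-\mathbf h\,m(\mathbf h)\big)+N\int_{\mathbf h}^{h^*}\big(U'(m(h))-h\big)\dot m\,dh .$$

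Since $U'(m(h))-h=O_{\mathbb P}(N^{-1/2})$ on $I_L$, this is the same for all branches up to $o_{\mathbb P}(1)$. The theorem now follows from Theorem 1.1. ∎

*Proof of Proposition 5.1.* Put $\bar r=r/\sqrt N$ and

$$\Sigma(m,\bar r,h)=\frac12\log\frac{1-m^2}{\alpha_0}-\frac{h^2(1-m^2)}{2\alpha_0}+\frac{\bar r^2}4-\frac{(\bar r-hm)^2}{2(1+\alpha_0)}.$$

The computation leading to (2.1) now gives the weight

$$\mathsf w_N(m,r)=(2+o(1))\sqrt{\frac{N\alpha_0}{\pi(1+\alpha_0)}}\,(1-m^2)^{-3/2}e^{N\Sigma(m,\bar r,U'(m))}.$$

The rank-one term of the Hessian multiplies the determinant by

$$\Omega_j=1-U''(m)(1-m^2)N^{2/3}\,\hat{\mathbf v}\cdot A^{-1}\hat{\mathbf v}.$$

Here $A$ is the matrix associated with $r_j$, and $\hat{\mathbf v}$ is an independent uniform unit vector. This term raises the index by one exactly when $\Omega_j<0$. Hence

$$\mathbb E\,\mathrm{Crt}_{N,\ell}=\int\mathbb E\big[\mathsf w_N(m,r_\ell)(\Omega_\ell)_++\mathsf w_N(m,r_{\ell-1})(\Omega_{\ell-1})_-\big]\,dm,\tag{5.1}$$

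where the second term is absent for $\ell=0$.

The exponent in (2.2) is $N\Sigma_G(\bar r)+o(1)$, where $\Sigma_G(\bar r)=-\frac12\log\alpha+\bar r^2/4-\bar r^2/(2(1+\alpha))$. Put $\bar r_N=\sqrt\alpha+1/\sqrt\alpha=2+O(N^{-2/3})$. Direct substitution shows that $\Sigma-\Sigma_G$ and its gradient vanish at $(m_N,\bar r_N,h_N)$. Its second-order term in $(m,h)$ tends to

$$-\frac{\big((m-m_N)/\alpha_0-(h-h_N)\big)^2}{1+\alpha_0}.$$

So, for $|\bar r-2|\le\varepsilon_1$ and $|m-m_c|\le\varepsilon_0$, with both constants small,

$$\Sigma(m,\bar r,U'(m))-\Sigma_G(\bar r)\le-c(m-m_N)^2+C(\bar r-\bar r_N)^2 .$$

For $r=2\sqrt N-N^{-1/6}x$ with $x$ bounded, Laplace's method gives

$$\frac1{\mathsf w_N(r)}\int_{|m-m_c|\le\varepsilon_0}\mathsf w_N(m,r)\,dm\longrightarrow\frac1{1-(k-1)\alpha_0}.$$

By (R1) and (R2), $\Omega_j\to1-(k-1)\alpha_0>0$ in probability as $N\to\infty$ and $m\to m_c$. The two factors cancel.

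It remains to justify the passage to the limit in (5.1). For $|\bar r-2|\le\varepsilon_1$ we have $N(\bar r-\bar r_N)^2\le2\sqrt{\varepsilon_1}|x|^{3/2}+o(1)$. For $|\bar r-2|>\varepsilon_1$ we have $\Sigma\le-c$ once $\varepsilon_0$ is small, because $\Sigma(m_c,\cdot,m_c)$ is a strictly concave quadratic with maximum $0$ at $2$. Finally, $\mathbb E_{\hat{\mathbf v}}|\Omega_j|\le1+CN^{-1/3}\sum_i|a^N_i|^{-1}$. Lemma B.1(d) then gives uniform integrability if $\varepsilon_1$ is small.

For $k=1$ we must also treat $|m-m_c|>\varepsilon_0$. Here $\Omega_j=1$. With $t=(1-m^2)/\alpha_0$,

$$\max_{\bar r}\Sigma(m,\bar r,m_c)=\tfrac12(\log t-t+1)\le0,$$

and $\Sigma(\cdot,\cdot,m_c)$ vanishes only at $(m,\bar r)=\pm(m_c,2)$. Since $\mathbb P(r_\ell<0)\le Ce^{-cN}$, this range contributes $o(1)$. ∎

*Proof of Proposition 5.2.* We use (2.1), keeping track of the field vector $\sqrt N\mathbf h\mathbf v$. Under $Q_{N,\ell}$ this vector is Gaussian and independent of $T$. Its $e$-component has mean $h_N^2r/(1+\alpha)$ and bounded variance. Its part orthogonal to $e$ is centered, with covariance $h_N^2\alpha_0/\alpha$ times the identity. Hence $m=m_N+O(N^{-1/2})$. Here and below, $O(\cdot)$ refers to all moments under the measure in (2.1).

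Regression of $D^2f_0(e)[e,\cdot]$ on $Df_0(e)$ shows that the spherical gradient of $r$ is

$$\nabla r=-\sqrt N\mathbf h\,\mathbf v_\perp/\alpha_0+\mathbf z .$$

Here $\mathbf v_\perp$ is the tangential part of $\mathbf v$, and $\mathbf z$ is an independent isotropic Gaussian vector whose coordinates have bounded variance.

Let $\mathrm{gap}(\sigma)$ be the smallest modulus of an eigenvalue of $A_\sigma$. Restrict to $\mathrm{gap}\ge\eta$ and $\mathbf h\in I_L$. Differentiating the critical point equation and using Lemma B.1(c), we get

$$\dot\sigma=N^{2/3}A^{-1}\mathbf v_\perp,\qquad|\dot\sigma|=O(N^{1/6}),\qquad\dot m=\mathbf v_\perp\cdot\dot\sigma=\alpha_0+O(N^{-1/3}).$$

Consequently

$$\dot r=\sqrt Nm+\nabla r\cdot\dot\sigma=\sqrt N(m-\mathbf h\,\dot m/\alpha_0)+\mathbf z\cdot\dot\sigma=O(N^{1/6}).$$

An eigenvalue of $r-G$ with unit eigenvector $\mathbf a$ has derivative

$$\dot r-\sqrt\theta\,T[\mathbf a,\mathbf a,\dot\sigma]+2(\mathbf a\cdot\dot\sigma)(\mathbf a\cdot\nabla r)=O(N^{1/6}).$$

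The density of $\mathbf h$ is at least $c_L\sqrt N$ on $I_L$. Therefore

$$\mathbb E\int_{I_L}\sum_\sigma\Big(N^{1/6}|\dot\sigma|+N^{2/3}|\dot m-\alpha_0|+\Big|\frac{d\,\mathrm{gap}}{dh}\Big|\Big)dh\le C_{\eta,L}N^{-1/6},$$

where the sum runs over the critical points of $f_h$ with index at most $\ell$ and gap at least $\eta$.

By (2.1) and (R1), for small $\eta$ all critical points of $f_{\mathbf h}$ of index at most $\ell$ have gap at least $2\eta$, with probability close to one. By Markov's inequality, with probability tending to one no branch starting from such a point reaches gap $\eta$ inside $I_L$. The implicit function theorem then continues the branches across $I_L$, and the last display gives the two estimates. ∎

## Appendix A. Covariance computations

We use the notation of Sections 2 and 3. Put $\varepsilon=1-q$, $b=\theta\varepsilon$, and

$$\rho=\xi''(q),\qquad\tilde q=\xi_N'(q)/\alpha,\qquad V=\alpha(1-\tilde q^2)-\rho^2s^2,\qquad v=\frac V{V+\rho^2s^2},$$

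$$\Delta=\alpha\tilde q+q\rho,\qquad J=\frac{\alpha(\tilde q-q)}{\alpha(1-q\tilde q)+\rho s^2},\qquad V_+=\alpha+1-J\Delta .$$

We write $O_j$ for $O((\varepsilon+|\delta|)^j)$.

**Lemma A.1.** *Let $\varphi>0$ be small. Given $S'(0)=S'(\varphi)=0$, the variables $(r(0)\pm r(\varphi))/\sqrt2$ are independent, with variances $V_+$ and $V_-=b(1+O_1)$.*

*If also $r(0)=r(\varphi)=2\sqrt N$, then the conditional mean $f^*$ is the covariance of $f$ with $Df(\sigma)\cdot\varpi+Df(e)\cdot\varpi'$. Here*

$$\varpi=\frac{2\sqrt N}{V_+}\Big(-Je+\frac{1+qJ}su\Big),$$

*and $\varpi'$ is its image under the reflection exchanging $e$ and $\sigma$. At both points the second derivative of $f^*$ along the circle has the same value, which we write as $-\sqrt N\mu$. Moreover*

$$\begin{gathered}\rho=1-b+O_2,\qquad v=\tfrac32b(1+O_1),\qquad V=\tfrac34\theta s^4(1+O_1),\\ J=\tfrac\delta4+\tfrac b8+O_2,\qquad V_+=2+\tfrac\delta2-\tfrac b4+O_2,\end{gathered}\tag{A.1}$$

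$$\mu-v=\tfrac14b(\delta+3b)+\varepsilon O_2,\tag{A.2}$$

$$\Gamma_1:=1+\frac2{1+\alpha}-\frac4{V_+}-\frac v{2-v}+\frac{1-\rho}\rho-\frac{(1-\rho)^2}{2\rho^2}=-\frac{b(4\delta^2+4\delta b+13b^2)}{64}+\varepsilon O_3,\tag{A.3}$$

$$\Gamma_2:=\frac{2\alpha(q\tilde q-1)}{1+\alpha}+\rho s^2+\frac V{2\rho}=\varepsilon\Big(\frac{b^2}2-\frac{\delta b}4+O_3\Big).\tag{A.4}$$

The leading terms of (A.2) and (A.3) involve only $b$ and $\delta$. This cancellation is why the limit does not depend on $\xi$.

*Proof.* The covariance of $Df(\sigma)\cdot a$ and $Df(\sigma')\cdot a'$ is $\xi_N'(q)\,a\cdot a'+\xi''(q)(a\cdot\sigma')(a'\cdot\sigma)$. So the two vectors $\big(r(0)\pm r(\varphi),\,S'(0)\mp S'(\varphi)\big)/\sqrt2$ are independent, with covariance matrices

$$\begin{pmatrix}\alpha+1\pm q\Delta&\pm s\Delta\\ \pm s\Delta&\alpha\pm(\rho s^2-\alpha q\tilde q)\end{pmatrix}.$$

Gaussian regression and the identity $s^2\Delta/(\alpha(1-q\tilde q)+\rho s^2)=q+J$ give $V_\pm$ and $\varpi$. The covariance of $D^2f(e)[u,u]$ with $f(x)$ is $\xi''(e\cdot x)(u\cdot x)^2$. Differentiating it in the direction $\varpi$ gives

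$$\mu=\frac2{V_+}\Big(\alpha+1-2\rho-J\big(\alpha\tilde q+3q\rho-s^2\xi'''(q)\big)\Big).$$

Write $\xi_N'(q)=\alpha-\varepsilon(1-b_1)$ and $\rho=1-b_2$, so that $b_1=b/2+O(\varepsilon^2)$ and $b_2=b+O(\varepsilon^2)$. Put $\varsigma=\delta+b/2$. Then

$$J=\frac{\delta+b_1}{4+\delta-2\varepsilon-5b/2+O_2},\qquad\alpha\tilde q+3q\rho-s^2\xi'''(q)=4+\delta-4\varepsilon-5b+O_2,$$

$$v=2b_2-b_1-\tfrac14b^2+\tfrac12\varepsilon\varsigma+O_3,\qquad\mu=\big(1-\tfrac\delta4+\tfrac b8\big)\big(2b_2-b_1+\varsigma(\tfrac\varepsilon2+\tfrac{5b}8)\big)+O_3 .$$

The functions $v$, $\mu$ and $\Gamma_1$ are analytic in $(\varepsilon,\delta)$ near zero and vanish at $\varepsilon=0$. Their Taylor remainders are therefore divisible by $\varepsilon$. This gives (A.1) and (A.2).

Up to $O_3$, the three terms of $\Gamma_2/\varepsilon$ are

$$-2+\varepsilon+b_1-\tfrac12\varepsilon b-\tfrac12\delta(\varepsilon+\tfrac b2),\qquad2-\varepsilon-2b_2+\varepsilon b,\qquad v+\tfrac34b(b-\varepsilon).$$

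Their sum gives (A.4).

For (A.3), note that $\tilde q-q=\varepsilon(\varsigma+O_2)$. Put

$$q_1=\frac{q+\tilde q}2,\qquad q_2=\frac\Delta{\alpha+\rho}=q_1+\frac{(\tilde q-q)(\alpha-\rho)}{2(\alpha+\rho)},\qquad\Upsilon=\frac{(\tilde q-q)q_2}{1-q_1q_2}=\frac\varsigma2+O_2 .$$

The definition of $V_+$ can be rewritten as

$$\frac4{V_+}=\frac{4(2+\Upsilon)}{4+2\delta-\delta\Upsilon}=\frac4{1+\alpha}+\Upsilon-\frac{\delta^2\varsigma}8+\frac{\delta\varsigma^2}{16}+O_4 .$$

The midpoint rule gives

$$\frac12\log\frac{\alpha(1-v)}{\rho^2}=\int_q^{\tilde q}\frac{t\,dt}{1-t^2}=\Upsilon+\frac{\varsigma^3}{24}-\frac{\varsigma^2(\delta+b)}{16}+O_4 .$$

Up to $O_4$ we also have

$$\frac\delta{2+\delta}=\frac{\log\alpha}2-\frac{\delta^3}{24},\qquad-\frac v{2-v}=\frac{\log(1-v)}2+\frac{v^3}{24},\qquad\frac{1-\rho}\rho-\frac{(1-\rho)^2}{2\rho^2}=-\log\rho-\frac{b^3}3 .$$

Adding these, $\Gamma_1=-\delta^3/24-\varsigma^3/12+\delta^2\varsigma/8+9b^3/64-b^3/3+O_4$, which is (A.3). ∎

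## Appendix B. Estimates from random matrix theory

We use three published results, in addition to the semicircle law.

1. The points $(x_j^N)_j$ converge in finite-dimensional distributions to $(x_j)_j$, which are almost surely distinct [18].
2. For $t>0$, $\mathbb P(x_0^N<-t)\le C\exp(-c(t^{3/2}+N^{-1/3}t^2))$ [15, Theorem 1 and the large deviation bound after it].
3. Let $\mathcal S_N(\zeta)=\sum_j(x_j^N-\zeta)^{-1}-N^{1/3}$. Let $\bar{\mathcal S}_N(\zeta)=-\sqrt{-\zeta}+O(N^{-1/3}|\zeta|)$ be the same expression for the semicircle law. If $0\le\operatorname{Re}\zeta\le cN^{2/3}$ and $0<\operatorname{Im}\zeta\le cN^{2/3}$, then by [7, Theorem 1.1 and Remark 1.3],

$$\mathbb E|\mathcal S_N(\zeta)-\bar{\mathcal S}_N(\zeta)|^p\le(Cp)^{p/2}(\operatorname{Im}\zeta)^{-p}\qquad\text{for all }p\ge1.\tag{B.1}$$

**Lemma B.1.** *Fix $\ell$. There are absolute constants $c,\eta_0>0$ for which the following hold.*

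*(a) $\mathbb P(|x_\ell^N|>t)\le C_\ell\exp(-c(t^{3/2}+N^{-1/3}t^2))$.*

*(b) Every subsequence has a further subsequence along which the spectra can be coupled to be almost surely regular. The limit $\mathfrak s$ is a fixed measurable function of $(x_j)$ and $\ell$.*

*(c) For fixed $L$, all moments of $\#\{j:|x_j^N|\le L\}$ are bounded. For fixed $\eta>0$, so are those of $\operatorname{tr}A^{-2}$ and $\operatorname{tr}A^{-1}-N^{1/3}$ on the event $\min_i|a_i^N|\ge\eta$.*

*(d) The variables $\exp(\eta_0|x_\ell^N|^{3/2})\big(1+N^{-1/3}\sum_i|a^N_i|^{-1}\big)$ are uniformly integrable.*

*Proof.* (a) Suppose $x_\ell^N>t$, where $C_\ell\le t\le cN^{2/3}$. Then

$$\operatorname{Im}\mathcal S_N(t/2+it/64)\le64\ell/t+\tfrac18\operatorname{Im}\mathcal S_N(it).$$

The semicircle value of the left side is at least $\sqrt t/2$, and that of $\operatorname{Im}\mathcal S_N(it)$ is at most $\sqrt t$. So one of the two deviations is at least $c\sqrt t$. By (B.1), this has probability at most $Ce^{-ct^3}$. Larger $t$ and the other tail follow from monotonicity and result 2, applied at both edges.

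(b), (c) Let $K_N$ be the maximum of $t^{1/2}|\mathcal S_N(it)-\bar{\mathcal S}_N(it)|$ over integers $1\le t\le cN^{2/3}$. By (B.1) it has bounded moments. Since $\#\{j:|x_j^N|\le t\}\le2t\operatorname{Im}\mathcal S_N(it)$,

$$\#\{j:|x_j^N|\le t\}\le C(1+K_N)\,t^{3/2}\qquad(t\ge1).\tag{B.2}$$

On the event in (c), compare $\operatorname{tr}A^{-1}-N^{1/3}$ with $\mathcal S_N(i)$ term by term. By (B.2), each quantity in (c) is bounded by a polynomial in $K_N$ and $|x_\ell^N|$. This proves (c).

By Skorokhod's theorem we can couple along a subsequence so that, almost surely, $K_N$ and all the $x_j^N$ converge and (R4) holds. Then (B.2) gives (R1).

For a fixed integer $t$, the difference $\operatorname{tr}A^{-1}-N^{1/3}-\mathcal S_N(it)$ converges by dominated convergence, and its limit is a function of $(x_j)$. Also $\limsup_N|\mathcal S_N(it)+\sqrt{-it}|=O(t^{-1/2})$. Letting $t\to\infty$ proves (R2) and identifies $\mathfrak s$.

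Let $z=z_N$ be as in (R3). For each $t>0$, the integral of $t/(x^2+t^2)$ against $z^{-3/2}\sum_j\delta_{x_j^N/z}$ equals $z^{-1/2}\operatorname{Im}\mathcal S_N(izt)$, which tends to $\sqrt{t/2}$. Every vague limit of these measures is supported on $[0,\infty)$. By uniqueness for Stieltjes transforms in the variable $x^2$, it is $\pi^{-1}\sqrt x\,dx$. Fatou's lemma now gives

$$\liminf_Nz^{-1/2}\big(\operatorname{tr}A^{-1}-\operatorname{tr}(A+z)^{-1}\big)\ge\int_0^\infty\frac{\sqrt x\,dx}{\pi x(x+1)}=1,$$

since the $\ell$ negative terms stay bounded. Together with (R2), this is (R3).

(d) Let $\psi=\exp\big(\eta_0(1+(x_\ell^N)^2)^{3/4}\big)$. By (a), for small $\eta_0$ both $\psi$ and its derivative are bounded in $L^2$. Fix $j$ and put

$$\mathcal Y_j=N^{-1/3}\sum_{i\le j<i'}(x^N_{i'}-x^N_i)^{-1}\ge0 .$$

Integrate by parts against the GOE eigenvalue density, in the direction that shifts $x^N_0,\dots,x^N_j$ together. This gives

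$$\mathbb E[\psi\mathcal Y_j]=\mathbb E\Big[\psi\sum_{i\le j}\frac{r_i}{2\sqrt N}\Big]+O(N^{-1/3})=(j+1)\,\mathbb E\psi+o(1).$$

By (b), applied to the indices $0,\dots,j$, we have $\mathcal Y_j\to j+1$ in probability. Scheffé's lemma shows that $\psi\mathcal Y_j$ is uniformly integrable. Finally, $N^{-1/3}\sum_i|a^N_i|^{-1}\le\mathcal Y_\ell+\mathcal Y_{\ell-1}$, with $\mathcal Y_{-1}=0$. ∎

## References

[1] R. J. Adler and J. E. Taylor. *Random Fields and Geometry.* Springer, 2007.

[2] A. Auffinger and G. Ben Arous. Complexity of random smooth functions on the high-dimensional sphere. *Ann. Probab.* 41 (2013).

[3] A. Auffinger, G. Ben Arous and Z. Li. Sharp complexity asymptotics and topological trivialization for the $(p,k)$ spiked tensor model. arXiv:2106.09768.

[4] J.-M. Azaïs and M. Wschebor. *Level Sets and Extrema of Random Processes and Fields.* Wiley, 2009.

[5] D. Belius, J. Černý, S. Nakajima and M. Schmidt. Triviality of the geometry of mixed $p$-spin spherical Hamiltonians with external field. arXiv:2104.06345.

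[6] G. Ben Arous, S. Mei, A. Montanari and M. Nica. The landscape of the spiked tensor model. *Comm. Pure Appl. Math.* 72 (2019).

[7] P. Bourgade, K. Mody and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. *Comm. Math. Phys.* 390 (2022). arXiv:2103.06841.

[8] H. Du and B. Huang. Overlap distribution of the critical Sherrington–Kirkpatrick model. arXiv:2608.08752.

[9] Y. V. Fyodorov. High-dimensional random fields and random matrix theory. arXiv:1307.2379.

[10] Y. V. Fyodorov and P. Le Doussal. Topology trivialization and large deviations for the minimum in the simplest random optimization. arXiv:1304.0024.

[11] Y. V. Fyodorov and C. Nadal. Critical behaviour of the number of minima of a random landscape at the glass transition point and the Tracy–Widom distribution. arXiv:1207.6790.

[12] B. Huang and M. Sellke. Strong topological trivialization of multi-species spherical spin glasses. arXiv:2308.09677.

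[13] P. Kivimae. Critical fluctuations for the spherical Sherrington–Kirkpatrick model in an external field. arXiv:1908.07512.

[14] B. Lacroix-A-Chez-Toine, P. Le Doussal and V. Ros. Typical number and stability of equilibria in large non-reciprocal complex systems. arXiv:2611.08324.

[15] M. Ledoux and B. Rider. Small deviations for beta ensembles. *Electron. J. Probab.* 15 (2010). arXiv:0912.5040.

[16] D. Mehta, J. D. Hauenstein, M. Niemerg, N. J. Simm and D. A. Stariolo. Energy landscape of the finite-size mean-field 2-spin spherical model and topology trivialization. arXiv:1409.8303.

[17] G. Pisier. Probabilistic methods in the geometry of Banach spaces. *Lecture Notes in Math.* 1206, Springer, 1986.

[18] J. Ramírez, B. Rider and B. Virág. Beta ensembles, stochastic Airy spectrum, and a diffusion. *J. Amer. Math. Soc.* 24 (2011).

[19] V. Ros, G. Ben Arous, G. Biroli and C. Cammarota. Complex energy landscapes in spiked-tensor and simple glassy models: ruggedness, arrangements of local minima, and phase transitions. *Phys. Rev. X* 9 (2019).

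[20] E. Subag. The geometry of the Gibbs measure of pure spherical spin glasses. *Invent. Math.* 210 (2017).

[21] E. Subag and O. Zeitouni. The extremal process of critical points of the pure $p$-spin spherical spin glass model. *Probab. Theory Related Fields* 168 (2017).

[22] A. S. Üstünel and M. Zakai. The change of variables formula on Wiener space. *Séminaire de Probabilités* 31 (1997), 24–39.
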